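\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Mg}{\mathcal{M}_g}
\newcommand{\tI}{\mathrm{I}}
\newcommand{\tII}{\mathrm{II}}
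\newcommand{\tIII}{\mathrm{III}}
\newcommand{\tIV}{\mathrm{IV}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{The stable cohomology of moduli spaces of elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cE_{g,N}$ be the moduli stack of minimal elliptic surfaces with section, irregularity $g$, and holomorphic Euler characteristic $N$. We prove the analogue of Mumford's conjecture for these stacks. In a range of degrees growing linearly with $g$ and $2N-g$, the rational cohomology of $\cE_{g,N}$ is a polynomial ring on explicit $\kappa$-classes, with $\min(d+2,10)$ generators in degree $2d$. More generally, we determine the stable cohomology under any open restriction on the Kodaira types of the fibers. For surfaces with only nodal fibers, it is the stable cohomology of $\Mg$. We also show that for $N\geq g\geq 2$ the Chow ring of $\cE_{g,N}$ vanishes above codimension $4g+5$, and that complete subvarieties have dimension at most $g+7$.
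\end{abstract}
\maketitle

\section{Introduction}
Moduli spaces usually come in infinite series, and their cohomology can be simpler in the limit than it is for any one member. The basic example is the moduli space $\Mg$ of smooth curves. Harer \cite{Harer} showed that $H^i(\Mg)$ is independent of $g$ when $g$ is large compared to $i$. Mumford \cite{Mumford} conjectured that the limit is the polynomial ring on the $\kappa$-classes, and Madsen and Weiss \cite{MW} proved this. Their theorem was extended to curves with a continuous map to a simply connected space by Cohen and Madsen \cite{CM1,CM2}. Ebert and Randal-Williams \cite{ERW} deduced the stable cohomology of the universal Picard stack.

One can ask Mumford's question for algebraic surfaces: does the cohomology of their moduli spaces stabilize as the numerical invariants grow, and is the limit freely generated by tautological classes? Elliptic surfaces with section form a series with two invariants, the genus $g$ of the base curve and $N=\chi(\cO)$. The earlier results that we know of keep the base curve fixed. Over $\pp^1$, Canning and Kong \cite{CK} computed the rational Chow ring, and Canning, Di Lorenzo, and Inchiostro \cite{CDI} studied the integral one. For a fixed curve of any genus, Banerjee, Park, and Schmitt \cite{BPS} studied the stable cohomology of spaces of maps to weighted projective stacks, which covers elliptic surfaces with semistable fibers. When both the curve and the fundamental line bundle are fixed, Aumonier's h-principle \cite{Aumonier} compares spaces of Weierstrass equations with spaces of continuous sections.

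Here we answer the question for the full moduli stack $\cE_{g,N}$, on which the base curve varies and all Kodaira fibers are allowed. Let $\pi:\cC\to\cE_{g,N}$ be the universal base curve and $\cL$ the fundamental line bundle on $\cC$ (see Section 2). Set
\[
\psi=c_1(\omega_\pi),\qquad \ell=c_1(\cL),\qquad \kappa_{a,b}=\pi_*(\psi^a\ell^b).
\]
The class $\kappa_{a,b}$ is algebraic of codimension $a+b-1$.

\begin{thm}\label{main}
Let $i\geq 0$, and suppose that $g\geq 2i+6$ and $2N\geq g+3i+3$.
\begin{enumerate}
\item The ring homomorphism
\[
\qq[\kappa_{a,b}\,:\,a\geq 0,\ 0\leq b\leq 9,\ a+b\geq 2]\longrightarrow H^*(\cE_{g,N})
\]
is an isomorphism in degrees at most $i$.
\item In these degrees, the Betti numbers of $\cE_{g,N}$ are the coefficients of
\[
\prod_{d\geq 1}(1-t^{2d})^{-\min(d+2,\,10)}.
\]
\end{enumerate}
\end{thm}

In particular, the stable cohomology is algebraic and vanishes in odd degrees. The lower bound on $N$ keeps us away from special linear series, and we make no claim when $N$ is small compared to $g$.

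The generators can be matched with Kodaira's list of singular fibers, and the theorem then extends to open substacks. For a set $S$ of Kodaira types, let $\cE^S_{g,N}\subset\cE_{g,N}$ be the locus of surfaces all of whose fibers have type in $S$. We consider sets that contain $\tI_0$ and $\tI_1$ and are open of some order $r$, meaning that they are given by an open condition on Weierstrass equations modulo the $r$th power of a local parameter (Definition \ref{open}). The set of all types, the set of semistable types, and the set $\{\tI_0,\tI_1\}$ are open of order $6$.

For a type $\tau$, let $\cC_\tau\subset\cC$ be the locus of points over which the fiber has type $\tau$. In the range considered below it has the codimension $c(\tau)$ listed in Table \ref{table}. We put
\[
\kappa^\tau_a=\pi_*\big(\psi^a\cdot[\overline{\cC_\tau}]\big)\in H^{2(c(\tau)+a-1)}(\cE^S_{g,N}).
\]

\begin{thm}\label{types}
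Let $S$ be open of order $r$, and suppose that $g\geq 2i+6$ and $4N\geq 2g+r(i+1)$. In degrees at most $i$, the ring $H^*(\cE^S_{g,N})$ is freely generated by those of the following classes that have positive degree:
\begin{enumerate}
\item $\kappa^\tau_0$, for each $\tau\in S$ of the form $\tI_n$ or $\tI_n^*$ with $n\geq1$;
\item $\kappa^\tau_a$ with $a\geq 0$, for each other $\tau\in S$.
\end{enumerate}
\end{thm}

Thus the loci of surfaces with a degenerate fiber satisfy no stable relations, and they account for all the stable cohomology that does not come from the base curve.

\begin{cor}\label{nodal}
Let $S=\{\tI_0,\tI_1\}$. Under the hypotheses of Theorem \ref{main}, the pullback $H^*(\Mg)\to H^*(\cE^S_{g,N})$ is an isomorphism in degrees at most $i$.
\end{cor}

When $g$ is fixed and $N$ grows, the dimension $10N+2g-2$ of $\cE_{g,N}$ is unbounded, but the Chow ring is concentrated in bounded codimension. The following extends a result of \cite{CK} from $\pp^1$ to higher genus. Put
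\begin{equation}\label{euler}
e=\prod_{k=0}^{3}(4\ell+k\psi)\prod_{k=0}^{5}(6\ell+k\psi).
\end{equation}

\begin{thm}\label{chow}
Let $N\geq g\geq 2$, and let $\pi:\cC\to\cP$ be the universal curve over the universal Picard stack of genus $g$ and degree $N$.
\begin{enumerate}
\item We have $A^*(\cE_{g,N})=A^*(\cP)/\pi_*\big(e\cdot A^*(\cC)\big)$, and this ring vanishes in codimension greater than $4g+5$.
\item Every complete subvariety of the coarse space of $\cE_{g,N}$ has dimension at most $g+7$.
\end{enumerate}
\end{thm}

As in \cite{CK}, our relations come from bundles of principal parts and excision. To compute cohomology we also need all the higher syzygies among these relations. We resolve the excised locus by marking several bad fibers at once, and identify the resulting complex with the Koszul complex of a regular sequence. Resolutions of this kind go back to Vassiliev \cite{Vassiliev} and were applied to stable cohomology by Tommasi \cite{Tommasi}. We use the alternating version found in \cite{Banerjee,BPS,DH}. Our local computation follows Kazarian's method of stratifying a classifying space by singularity type \cite{Kazarian}.

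Section 2 reviews Weierstrass data, their jets, and the theorem of Cohen and Madsen. Section 3 contains the proofs of Theorems \ref{main} and \ref{types} and of Corollary \ref{nodal}. In Section 4, we prove Theorem \ref{chow} and show that the Chern classes of the Hodge bundle are stably independent.

\subsection*{Notations and Conventions}
\begin{enumerate}
\item We work over $\cc$, and $g\geq2$ and $N\geq 1$ throughout.
\item Cohomology and Chow groups have rational coefficients. For quotient stacks they are the equivariant groups \cite{EG}.
\item We write $H^*_Z(Y)$ for cohomology with supports in a closed substack $Z$ of a smooth stack $Y$. It vanishes in degrees less than twice the codimension of $Z$.
\item The symbols $\pi$, $\cC$, $\cL$, $\psi$, and $\ell$ are also used after base change.
\end{enumerate}

\section{Weierstrass Data and Their Jets}
We begin with the description of elliptic surfaces by Weierstrass equations. Our reference is Miranda \cite{Miranda}.

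\begin{definition}
A Weierstrass datum of type $(g,N)$ consists of:
\begin{enumerate}
\item a smooth projective curve $C$ of genus $g$,
\item a line bundle $L$ of degree $N$ on $C$, called the fundamental line bundle,
\item sections $A\in H^0(C,L^4)$ and $B\in H^0(C,L^6)$.
\end{enumerate}
It is minimal if $\Delta=4A^3+27B^2$ is nonzero and there is no point $p\in C$ with $v_p(A)\geq4$ and $v_p(B)\geq 6$.
\end{definition}

Resolving the singularities of $y^2=x^3+Ax+B$ gives a bijection between isomorphism classes of minimal Weierstrass data and isomorphism classes of minimal elliptic surfaces with section, $q=g$, and $\chi(\cO)=N$ \cite[Lectures II and III]{Miranda}. We define $\cE_{g,N}$ to be the stack of minimal Weierstrass data.

Let $\cP$ be the universal Picard stack of pairs $(C,L)$. We do not rigidify it, so it is smooth of dimension $4g-4$ and its universal curve $\pi:\cC\to\cP$ carries a universal line bundle $\cL$. If $4N>2g-2$, which holds in all of our theorems, the stack of all Weierstrass data is the vector bundle
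\[
\cV=\pi_*(\cL^4\oplus\cL^6)
\]
over $\cP$. It has dimension $d=10N+2g-2$ and contains $\cE_{g,N}$ as an open substack. The complement of the zero section in $\cV$ is a separated Deligne--Mumford stack, since it is a bundle of weighted projective stacks over the universal Jacobian.

The Kodaira type of the fiber over $p$ is read from the orders of vanishing at $p$ as in Table \ref{table}; see \cite[Lecture IV]{Miranda}. The last row defines $c(\tau)$.

\begin{table}[ht]
\[
\begin{array}{c|cccccccccc}
\tau&\tI_0&\tI_n&\tII&\tIII&\tIV&\tI_0^*&\tI_n^*&\tIV^*&\tIII^*&\tII^*\\ \hline
v(A)&\geq0&0&\geq1&1&\geq2&\geq2&2&\geq3&3&\geq4\\
v(B)&\geq0&0&1&\geq2&2&\geq3&3&4&\geq5&5\\
v(\Delta)&0&n&2&3&4&6&n+6&8&9&10\\ \hline
c(\tau)&0&n&2&3&4&5&n+5&7&8&9
\end{array}
\]
\caption{The Kodaira types, with $n\geq 1$.}\label{table}
\end{table}

Fix $r\geq 6$. Let $J=(\cc[z]/z^r)^{\oplus2}$ be the space of jets
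\[
A=\sum_{k<r}a_kz^k,\qquad B=\sum_{k<r}b_kz^k.
\]
Let $G$ be the automorphism group of the pair consisting of $\Spec\cc[z]/z^r$ and its trivial line bundle. It acts on $J$, with $A$ and $B$ regarded as sections of the fourth and sixth powers of the line bundle. The group $G$ is the semidirect product of a torus $T=\Gm^2$ and a unipotent group. Hence $G$-equivariant and $T$-equivariant cohomology agree, and
\[
H^*([J/G])=H^*(BG)=R:=\qq[\psi,\ell].
\]
Here $\psi$ and $\ell$ have degree $2$, and they pull back to the classes of the same name under the map $\cC\to BG$ sending $(C,L,p)$ to $(rp,L|_{rp})$. The coordinates $a_k$ and $b_k$ are sections of the $T$-equivariant line bundles of classes $4\ell+k\psi$ and $6\ell+k\psi$. We call these classes their weights.

Table \ref{table} partitions $J$ into $G$-invariant strata $J_\tau$. A jet does not distinguish among the types $\tI_n$ with $n\geq r$, or among the types $\tI_n^*$ with $n\geq r-3$, so each of these two collections gives a single stratum. The nonminimal jets, with $v(A)\geq4$ and $v(B)\geq6$, form one more. We list the strata in the order
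\begin{equation}\label{order}
\tI_0,\ \tI_1,\dots,\ \tI_{\geq r},\ \tII,\ \tIII,\ \tIV,\ \tI_0^*,\ \tI_1^*,\dots,\ \tI^*_{\geq r-3},\ \tIV^*,\ \tIII^*,\ \tII^*,\ \text{nonminimal}.
\end{equation}
By the table, the union of any stratum with all the later ones is closed.

\begin{definition}\label{open}
A set $S$ of Kodaira types containing $\tI_0$ and $\tI_1$ is open of order $r$ if
\begin{enumerate}
\item it contains all or none of the $\tI_n$ with $n\geq r$, and all or none of the $\tI_n^*$ with $n\geq r-3$,
\item the union $J_S\subset J$ of the corresponding strata is open.
\end{enumerate}
We write $\Sigma=J\smallsetminus J_S$, and we let $I_S\subset R$ be the kernel of $R\to H^*([J_S/G])$.
\end{definition}

\begin{rem}\label{larger}
A set that is open of order $r$ is also open of every larger order. The ideal $I_S$ does not depend on the order, because truncation of jets is a $T$-equivariant vector bundle.
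\end{rem}

Let $\cC^n$ be the $n$th fiber power of $\cC$ over $\cP$, and let $\cF_n\subset\cC^n$ be the open substack where the points are distinct. Taking the jet of $(A,B)$ at the $m$th point gives morphisms
\[
\ev_m:\cV\times_{\cP}\cC^n\longrightarrow[J/G].
\]

\begin{lem}\label{jets}
If $4N-rn>2g-2$, then
\[
\cV\times_{\cP}\cF_n\longrightarrow\cF_n\times_{BG^n}[J/G]^n
\]
is a surjection of vector bundles over $\cF_n$.
\end{lem}
\begin{proof}
The target is the direct sum of the bundles of principal parts of order $r-1$ of $\cL^4\oplus\cL^6$ at the $n$ points. On a fiber, the map restricts sections to the divisor $D=r(p_1+\dots+p_n)$. It is surjective because $L^4(-D)$ and $L^6(-D)$ have degree greater than $2g-2$.
\end{proof}

Finally, we state the topological input. Let
\[
K=\qq[\kappa_{a,b}\,:\,a,b\geq0,\ a+b\geq2]
\]
be the polynomial ring on symbols $\kappa_{a,b}$ of degree $2(a+b-1)$. Let $\cF_n^{\mathrm{fr}}\to\cF_n$ be the $T^n$-torsor of choices of a nonzero tangent vector and a nonzero vector of $L$ at each marked point. Thus $\cF_0^{\mathrm{fr}}=\cP$.

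\begin{thm}[\cite{MW,CM1,CM2,ERW}]\label{CM}
For every $n\geq0$, the map $K\to H^*(\cF_n^{\mathrm{fr}})$ is an isomorphism in each degree $q$ with $2q+4\leq g$.
\end{thm}

\begin{rem}
Cohen and Madsen state their result for the space of smooth surfaces of genus $g$ with $n$ boundary circles and a map to a simply connected space, fixed on the boundary. The stack $\cF_n^{\mathrm{fr}}$ has the homotopy type of a component of this space for the target $\cc\pp^\infty$. Indeed, the complex structures on a surface and the holomorphic structures on a line bundle form contractible spaces, and up to homotopy a framed point is the same as an embedded disc over which the bundle is trivialized. See \cite{ERW} for $n=0$, and \cite{RW} for a better stability range.
\end{rem}

\section{Computing the stable cohomology}
Throughout this section, $S$ is open of order $r$, and
\begin{equation}\label{range}
g\geq 2i+6,\qquad 4N\geq 2g+r(i+1).
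\end{equation}
In particular, Lemma \ref{jets} applies for all $n\leq i+1$. Let $\kappa:R^{\geq4}\to K$ be the linear map sending $\psi^a\ell^b$ to $\kappa_{a,b}$. It identifies $K$ with the symmetric algebra on $R^{\geq4}$.

Over $\cE^S_{g,N}$, the evaluation map from the universal curve takes values in $[J_S/G]$. Every element of $I_S$ therefore vanishes on the universal curve, and its push forward is a relation among the $\kappa$-classes. We will show that in degrees at most $i$ there are no other relations and no other classes.

\subsection{The local relations}
We first compute the equivariant cohomology of the strata in \eqref{order}.

\begin{lem}\label{strata}
Each stratum of $J$ is smooth, and its equivariant cohomology is concentrated in even degrees. More precisely:
\begin{enumerate}
\item For $\tau=\tI_n$ with $1\leq n<r$, and for $\tau=\tI_n^*$ with $1\leq n<r-3$, the stratum $J_\tau$ has codimension $c(\tau)$ and $H^*([J_\tau/G])=\qq$.
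\item For $\tau\in\{\tI_0,\tII,\tIII,\tIV,\tI_0^*,\tIV^*,\tIII^*,\tII^*\}$, the stratum $J_\tau$ has codimension $c(\tau)$ and $H^*([J_\tau/G])=\qq[\psi]$.
\item The strata $\tI_{\geq r}$ and $\tI^*_{\geq r-3}$ have codimensions $r$ and $r+2$, and equivariant cohomology $\qq[\psi]$. The nonminimal stratum is a linear subspace of codimension $10$.
\end{enumerate}
\end{lem}
\begin{proof}
We work $T$-equivariantly. The sta\-te\-ment about the nonminimal stratum is clear. For $\tau=\tII,\tIII,\tIV,\tIV^*,\tIII^*,\tII^*$, the stratum is defined by the vanishing of $c(\tau)$ coordinates and the nonvanishing of one more, namely $b_1,a_1,b_2,b_4,a_3,b_5$ respectively. Its equivariant cohomology is the quotient of $R$ by the weight of that coordinate. Each of these weights involves $\ell$, so the quotient is $\qq[\psi]$.

The stratum $J_{\tI_0}$ is a vector bundle over $D=\{4a_0^3+27b_0^2\neq0\}$. The torus acts on $D$ through the character $\ell$, and $[D/\Gm]$ is a Deligne--Mumford stack with coarse space the affine $j$-line. Thus we obtain $R/(\ell)$. The stratum $J_{\tI_0^*}$ is defined by $a_0=a_1=b_0=b_1=b_2=0$ and $(a_2,b_3)\in D$. The weights of $a_2$ and $b_3$ are $2(2\ell+\psi)$ and $3(2\ell+\psi)$, and we obtain $R/(2\ell+\psi)$ in the same way.

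Write $\Delta=\sum\delta_kz^k$. For $k\geq1$, the difference $\delta_k-54b_0b_k$ depends only on $A$ and $b_0,\dots,b_{k-1}$. Where $b_0\neq0$, we can therefore replace the coordinates $b_1,\dots,b_{r-1}$ by $\delta_1,\dots,\delta_{r-1}$. For $1\leq n<r$, the stratum $J_{\tI_n}$ is then given by
\[
(a_0,b_0)=(-3x^2,2x^3),\qquad x\neq0,\qquad \delta_1=\dots=\delta_{n-1}=0,\qquad\delta_n\neq0.
\]
It has codimension $n$ and is a vector bundle over the torus with coordinates $x$ and $\delta_n$. Their weights $2\ell$ and $12\ell+n\psi$ are linearly independent, so the equivariant cohomology is $\qq$. On the stratum $\tI_{\geq r}$ all the $\delta_k$ vanish, and we obtain $R/(\ell)$.

The starred types are handled by applying the last paragraph to $(A/z^2,B/z^3)$, whose discriminant is defined modulo $z^{r-3}$. The codimension increases by $5$, and $2\ell$ is replaced by $2\ell+\psi$ in the weights.
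\end{proof}

\begin{prop}\label{local}
There is an exact sequence
\[
0\to H^*_{[\Sigma/G]}([J/G])\to R\to H^*([J_S/G])\to0.
\]
In particular, $I_S=H^*_{[\Sigma/G]}([J/G])$, and $I_S\subset R^{\geq4}$. A basis of $R/I_S$ is given by the classes $\psi^a[\overline{J'}]$, where $J'$ runs over the strata in $J_S$, and $a=0$ for the strata in Lemma \ref{strata}(1), while $a\geq0$ is arbitrary for the others.
\end{prop}
\begin{proof}
The order \eqref{order} induces filtrations of $\Sigma$ and of $J_S$ by closed subsets whose successive differences are strata. By Lemma \ref{strata} and Poincar\'e duality, each stratum has equivariant Borel--Moore homology only in even degrees. All the localization sequences therefore break into short exact sequences. It follows that $\Sigma$ and $J_S$ have only even equivariant Borel--Moore homology, which gives the exact sequence. It also follows that lifting a basis for each stratum in $J_S$ gives a basis for $J_S$, and the stated classes are such lifts. Finally, $\Sigma$ has codimension at least $2$, because $S$ contains $\tI_0$ and $\tI_1$. Hence $I_S\subset R^{\geq4}$.
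\end{proof}

\subsection{Marking the bad fibers}
Call a point $p\in C$ bad for $(C,L,A,B)$ if the jet of $(A,B)$ at $p$ lies in $\Sigma$. Let
\[
Z_n\subset\cV\times_{\cP}\cF_n
\]
be the closed substack where all $n$ marked points are bad. By Lemma \ref{jets},
\begin{equation}\label{dimension}
\operatorname{codim}Z_n\geq2n,\qquad\dim Z_n\leq d-n\qquad\text{for }n\leq i+1.
\end{equation}
By Proposition \ref{local}, an element $\alpha\in I_S$ has a unique lift to cohomology with supports in $[\Sigma/G]$. We write $\ev_m^*\alpha$ for the pullback of this lift. It is a class with supports in the locus where the $m$th point is bad.

\begin{lem}\label{marked}
For $n\leq i+1$, the map
\[
K\otimes I_S^{\otimes n}\longrightarrow H^*_{Z_n}(\cV\times_{\cP}\cF_n),\qquad
f\otimes\alpha_1\otimes\dots\otimes\alpha_n\longmapsto f\prod_{m=1}^n\ev_m^*\alpha_m,
\]
is an isomorphism in degrees at most $4n+i+1$.
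\end{lem}
\begin{proof}
By Lemma \ref{jets} and homotopy invariance, we may replace $\cV\times_{\cP}\cF_n$ by $\cF_n\times_{BG^n}[J/G]^n$, with supports in the preimage of $[\Sigma/G]^n$. The fiber $F$ of the projection to $[J/G]^n$ is the $G^n$-torsor over $\cF_n$ classified by $\cF_n\to BG^n$. It is an iterated affine bundle over $\cF_n^{\mathrm{fr}}$. By Theorem \ref{CM} and \eqref{range}, the map $K\to H^*(F)$ is an isomorphism in degrees at most $i+1$.

Because $G$ is connected, the base $[J/G]^n$ is simply connected. By the K\"unneth formula, the Serre spectral sequence with supports has
\[
E_2^{p,q}=(I_S^{\otimes n})^p\otimes H^q(F),
\]
and this vanishes for $p<4n$. The rows with $q\leq i+1$ consist of permanent cycles, since the classes in $K$ are defined on the total space. Any nonzero differential thus starts in total degree at least $4n+i+2$. In smaller degrees, our map induces an isomorphism on associated graded groups.
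\end{proof}

\subsection{The global relations}
We now assemble the stacks $Z_n$ into a resolution.

\begin{prop}\label{global}
The homomorphism $K/(\kappa(I_S))\to H^*(\cE^S_{g,N})$ is an isomorphism in degrees at most $i$.
\end{prop}
\begin{proof}
Let $\cU\subset\cV$ be the open substack of data with no bad point. The complement of $\cE^S_{g,N}$ in $\cU$ lies in the locus $\Delta=0$. This locus has codimension at least $i+1$, because the values of $(A,B)$ at $i+1$ given points are independent. So $\cU$ and $\cE^S_{g,N}$ have the same cohomology in degrees at most $2i$, and we work with $\cU$.

\emph{Step 1: Bounding the number of bad points.}
Let $Y\subset\cV$ be the closure of the image of $Z_{i+1}$. Let $Y_\infty\subset Y$ be the closed locus where every point of $C$ is bad. By \eqref{dimension}, we have $\dim Y\leq d-i-1$ and $\dim Y_\infty\leq d-2(i+1)$. The map $Z_n\to\cV$ has finite fibers away from $Y_\infty$ and $n$-dimensional fibers over $Y_\infty$. Hence, for $n\leq i$, the part of $Z_n$ over $Y$ has dimension at most $d-i-1$, or equivalently codimension at least $n+i+1$ in $\cV\times_{\cP}\cF_n$.

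Put $\cV^\circ=\cV\smallsetminus Y$, and let $Z_n^\circ$ be the part of $Z_n$ over $\cV^\circ$. The codimension estimate shows that restriction
\begin{equation}\label{restrict}
H^{j+2n}_{Z_n}(\cV\times_{\cP}\cF_n)\longrightarrow H^{j+2n}_{Z_n^\circ}(\cV^\circ\times_{\cP}\cF_n)
\end{equation}
is an isomorphism for $n\leq i$ and $j\leq2i$. Note that $\cV^\circ$ contains $\cU$. It is a smooth separated Deligne--Mumford stack, since $Y$ contains the zero section. Every point of $\cV^\circ$ has at most $i$ bad points.

\emph{Step 2: The resolution.}
The morphism $\nu:Z_1^\circ\to\cV^\circ$ is proper with finite fibers, hence finite. The stalk of $\cA=\nu_*\qq$ at a point is the space of functions on the set of its bad points. Wedging with the constant function $1$ defines a bounded complex of sheaves
\[
\qq\longrightarrow\cA\longrightarrow{\textstyle\bigwedge^2}\cA\longrightarrow\cdots.
\]
It is exact at every point outside $\cU$, because there $1\neq0$. Therefore it resolves the extension by zero of $\qq_{\cU}$.

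Let $W_n\subset\cV^\circ\times_{\cP}\cC^n$ be the $n$th fiber power of $Z_1^\circ$ over $\cV^\circ$. Then $\bigwedge^n\cA$ is the sign summand, for the symmetric group, of the direct image of $\qq_{W_n}$. Take the spectral sequence of the resolution in compactly supported cohomology, and dualize it. By Poincar\'e duality on $\cU$ and on the smooth stacks $\cV^\circ\times_{\cP}\cC^n$, we obtain
\begin{equation}\label{ss}
E_1^{-n,j}=H^{j+2n}_{W_n}(\cV^\circ\times_{\cP}\cC^n)^{\sgn}\ \Longrightarrow\ H^{j-n}(\cU).
\end{equation}
The edge map on the column $n=0$ is restriction to $\cU$. Up to a nonzero constant depending on $n$, the first differential is
\[
d_1=\sum_{m=1}^n(-1)^{m-1}\pr_{m*},
\]
where $\pr_m$ is the proper morphism forgetting the $m$th point.

Each point of $W_n\smallsetminus Z_n^\circ$ is fixed by a transposition, so this locus does not contribute to the sign summand. Thus restriction gives
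\begin{equation}\label{distinct}
E_1^{-n,j}\cong H^{j+2n}_{Z_n^\circ}(\cV^\circ\times_{\cP}\cF_n)^{\sgn}.
\end{equation}
This group is zero if $n>i$. By \eqref{dimension}, it is also zero if $j<2n$.

\emph{Step 3: The first differential.}
Consider the Koszul complex $K\otimes\bigwedge^\bullet I_S$, with differential
\[
\partial(f\otimes\alpha_1\wedge\dots\wedge\alpha_n)=\sum_{m=1}^n(-1)^{m-1}f\,\kappa(\alpha_m)\otimes\alpha_1\wedge\dots\wedge\widehat{\alpha_m}\wedge\dots\wedge\alpha_n.
\]
We place the degree $j+2n$ part of $K\otimes\bigwedge^nI_S$ in bidegree $(-n,j)$, so that $\partial$ preserves $j$. Define $\Phi:K\otimes\bigwedge^nI_S\to E_1^{-n,*}$ by
\[
\Phi(f\otimes\alpha_1\wedge\dots\wedge\alpha_n)=f\sum_{\sigma}\sgn(\sigma)\prod_{m=1}^n\ev_m^*\alpha_{\sigma(m)},
\]
where $\sigma$ runs over all permutations. Each product has supports in $W_n$.

To push such a product forward along $\pr_m$, we first enlarge its support to $\pr_m^{-1}(W_{n-1})$. This replaces the $m$th factor by its image in ordinary cohomology, which is the polynomial $\alpha_{\sigma(m)}$ in the classes $\psi$ and $\ell$ at the $m$th point. The other factors are pulled back along $\pr_m$. By the projection formula, $\pr_{m*}$ replaces the $m$th factor by $\kappa(\alpha_{\sigma(m)})$. All classes involved have even degree, and so
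\[
\sum_{m=1}^n(-1)^{m-1}\pr_{m*}\circ\,\Phi=n\,\Phi\circ\partial.
\]
After rescaling each column, $\Phi$ is a map of complexes.

\emph{Step 4: Degeneration.}
The map $\Phi$ is an isomorphism in each bidegree $(-n,j)$ with
\begin{equation}\label{window}
j\leq2i\qquad\text{and}\qquad j-n\leq i+1.
\end{equation}
Indeed, both sides vanish if $j<2n$. Otherwise $n\leq i$ and $j+2n\leq4n+i+1$, and we apply Lemma \ref{marked}, \eqref{restrict}, and \eqref{distinct}.

Suppose that $j-n\leq i$ and $j\geq2n$. Then $n\leq i$ and $j\leq2i$, so $(-n,j)$ and its two neighbors in the same row satisfy \eqref{window}. It follows that in total degree at most $i$, the second page of \eqref{ss} is the homology of the Koszul complex.

Since $K$ is the symmetric algebra on $R^{\geq4}$, a homogeneous basis of the subspace $I_S\subset R^{\geq4}$ is sent by $\kappa$ to part of a system of polynomial generators of $K$. Hence the Koszul homology is $K/(\kappa(I_S))$ for $n=0$ and zero for $n>0$. The differentials that hit $E^{0,j}$ start in total degree $j-1$ and in columns with $n>0$. For $j\leq i$ they therefore vanish from the second page on, and the edge map identifies $H^j(\cU)$ with the degree $j$ part of $K/(\kappa(I_S))$.
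\end{proof}

The quotient $K/(\kappa(I_S))$ is the symmetric algebra on $(R/I_S)^{\geq4}$, with degrees lowered by $2$. To deduce the results in the introduction, it only remains to choose a basis of this vector space.

\begin{proof}[Proof of Theorem \ref{main}]
Take $r=6$ and let $S$ consist of all types. Then \eqref{range} is the hypothesis of the theorem. The set $\Sigma$ is the linear subspace
\[
a_0=\dots=a_3=b_0=\dots=b_5=0.
\]
By Proposition \ref{local} and the Thom isomorphism, $I_S$ is generated by the product of the weights of these coordinates, which is the class $e$ from \eqref{euler}. The coefficient of $\ell^{10}$ in $e$ is nonzero. Hence the monomials $\psi^a\ell^b$ with $b\leq9$ form a basis of $R/I_S$, and part (1) follows from Proposition \ref{global}. For part (2), note that for each $m\geq1$ there are $\min(m+2,10)$ such monomials with $a+b=m+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{types}]
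By Remark \ref{larger}, we may compute a basis of $R/I_S$ by applying Proposition \ref{local} with $r'=r(i+1)$ in place of $r$. The strata $\tI_{\geq r'}$ and $\tI^*_{\geq r'-3}$ have codimension at least $r'$, so they only contribute generators of degree greater than $i$. The other basis elements are the classes $\psi^a[\overline{J_\tau}]$ with $\tau$ and $a$ as in the theorem, and they include all those that give generators of degree at most $i$.

Since $4N-r'>2g-2$, Lemma \ref{jets} shows that the evaluation map at one point is smooth for jets modulo $z^{r'}$. It therefore pulls $[\overline{J_\tau}]$ back to $[\overline{\cC_\tau}]$, and $\cC_\tau$ has codimension $c(\tau)$. Thus the generator corresponding to $\psi^a[\overline{J_\tau}]$ maps to $\kappa^\tau_a$. We conclude by Proposition \ref{global}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nodal}]
The class $\kappa_0^{\tI_1}$ has degree $0$. By Theorem \ref{types}, the generators are the classes $\kappa_a^{\tI_0}=\pi_*\psi^a$ with $a\geq2$. These are the pullbacks of Mumford's classes, which freely generate $H^*(\Mg)$ in degrees at most $i$ \cite{MW,RW}.
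\end{proof}

\section{The Chow Ring}
\subsection{Excision}
We now fix the genus. The first part of the following argument is that of Canning and Kong \cite[Section 3]{CK}, with the universal Picard stack as the base.

\begin{proof}[Proof of Theorem \ref{chow}(1)]
Because $N\geq g\geq2$, we have $4N-4>2g-2$ and $6N-6>2g-2$. Hence the map to the bundles of relative principal parts
\[
\pi^*\cV\longrightarrow P^3_\pi(\cL^4)\oplus P^5_\pi(\cL^6)
\]
is surjective. Its target has top Chern class $e$. Its kernel $\cK$ is a vector bundle over $\cC$, and it maps properly onto the locus in $\cV$ of data with a point where $v(A)\geq4$ and $v(B)\geq6$. Every class on $\cK$ is pulled back from some $\beta\in A^*(\cC)$, and its push forward to $A^*(\cV)=A^*(\cP)$ is $\pi_*(e\beta)$. By excision, the complement $\cU$ of the image of $\cK$ has
\[
A^*(\cU)=A^*(\cP)/\pi_*\big(e\cdot A^*(\cC)\big).
\]

The stack $\cP$ is a $\Gm$-gerbe over the rigidified Picard stack $\cJ$, a Deligne--Mumford stack of dimension $4g-3$. The line bundle $\det\pi_*\cL^4$ has nonzero weight $w$ for the scalar automorphisms. Let $u$ be its first Chern class divided by $w$. The complement of the zero section of this line bundle is a $\mu_w$-gerbe over $\cJ$, so $A^*(\cP)/(u)=A^*(\cJ)$. Therefore $A^*(\cP)$ is generated by $u$ over $A^*(\cJ)$.

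Write $\pi_*e\in A^9(\cP)$ as a polynomial in $u$ over $A^*(\cJ)$. We find the coefficient of $u^9$ by restricting to a fiber $B\Gm$ of $\cP\to\cJ$. In the cohomology of $C\times B\Gm$, we have $\ell=u+N\eta$ and $\psi=(2g-2)\eta$, where $\eta$ is the class of a point of $C$. Hence $\pi_*e$ restricts to
\[
4^46^6\Big(10N+\Big(\frac{6}{4}+\frac{15}{6}\Big)(2g-2)\Big)u^9=4^46^6(10N+8g-8)\,u^9,
\]
which is nonzero. Thus $1,u,\dots,u^8$ generate $A^*(\cU)$ as an $A^*(\cJ)$-module, and $A^k(\cU)=0$ for $k>4g+5$.

It remains to remove the locus $\Delta=0$ from $\cU$. There $(A,B)=(-3Q^2,2Q^3)$ for a nonzero section $Q$ of $L^2$. The curve $C$ and the divisor of $Q$ determine the datum up to finitely many choices, so this locus has dimension at most $3g-3+2N$. Its codimension is at least $8N-g+1>4g+5$, and removing it does not change the Chow ring.
\end{proof}

\subsection{Complete subvarieties}
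The vanishing just proved already bounds the dimension of a complete subvariety independently of $N$. Taking jets at a single point gives the better bound stated in the introduction.

\begin{proof}[Proof of Theorem \ref{chow}(2)]
By Diaz's theorem \cite{Diaz}, the image of a complete subvariety in the moduli space of curves has dimension at most $g-2$. It thus suffices to show that an irreducible complete subvariety $X$ on which the base curve $C$ is constant has dimension $m\leq9$. After passing to a finite cover and resolving, we obtain a smooth projective variety $X'$, generically finite over $X$, and a family of minimal Weierstrass data $(\cL,A,B)$ on $C\times X'$.

The discriminant defines a morphism $\delta:X'\to\Sym^{12N}C$. Suppose that $\delta$ contracts a curve with normalization $\Gamma$. On $C\times\Gamma$, the bundle $\cL^{12}$ is pulled back from $C$. Hence $\cL=L\boxtimes M$ with $M^{12}$ trivial. After a finite \'etale cover of $\Gamma$ trivializing $M$, the sections $A$ and $B$ are pulled back from $C$. So $\Gamma$ is also contracted in $X$. It follows that $\delta$ is generically finite onto its image.

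Fix $p\in C$ and put $u=c_1(\cL|_{\{p\}\times X'})$. The class $12u$ is the pullback under $\delta$ of the ample divisor $p+\Sym^{12N-1}C$. Therefore $u^m>0$. On the other hand, the jets of $A$ and $B$ at $p$, of orders $3$ and $5$, form a nowhere vanishing section of a rank $10$ bundle on $X'$. The top Chern class of this bundle is $4^46^6u^{10}$, so $u^{10}=0$ and $m\leq9$.
\end{proof}

\subsection{Hodge classes}
By the canonical bundle formula, the bundle of holomorphic $2$-forms on the surfaces parametrized by $\cE_{g,N}$ is $\mathbb{E}=\pi_*(\omega_\pi\otimes\cL)$. For surfaces over $\pp^1$, every polynomial in its Chern classes vanishes above codimension $16$ by \cite{CK}. No such bound holds uniformly in the genus.

\begin{prop}
Under the hypotheses of Theorem \ref{main}, the classes $c_1(\mathbb{E}),c_2(\mathbb{E}),\dots$ satisfy no polynomial relation of codimension at most $i/2$, either in cohomology or in the Chow ring.
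\end{prop}
\begin{proof}
It suffices to prove the statement in cohomology for the components of the Chern character. Write $x/(1-\exp(-x))=\sum\beta_mx^m$. Since $R^1\pi_*(\omega_\pi\otimes\cL)=0$, Grothendieck--Riemann--Roch gives $\ch_{m-1}(\mathbb{E})=\kappa(f_m)$ for $m\geq2$, where
\[
f_m=\sum_{k=0}^m\frac{\beta_{m-k}}{k!}\,\psi^{m-k}\ell^k\equiv\beta_m\psi^m+\beta_{m-1}\psi^{m-1}\ell\pmod{\ell^2}.
\]
The Bernoulli numbers of even index are nonzero, so $f_m$ is not divisible by $\ell^2$. As $e$ is divisible by $\ell^2$, the class of $f_m$ in $R/(e)$ is nonzero. The $f_m$ have distinct degrees, so the $\kappa(f_m)$ are part of a system of polynomial generators of $K/(\kappa(eR))$. The result follows from Proposition \ref{global}.
\end{proof}

\end{document}
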